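# Frobenius stability in the Adams spectral sequence: Hưng's conjecture and the Uniform Doomsday Conjecture

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $A$ be the mod 2 Steenrod algebra and $\mathrm{Ext}^{s,t}=\mathrm{Ext}_A^{s,t}(\mathbb F_2,\mathbb F_2)$. Let $E_r^{s,t}$ be the Adams spectral sequence of the sphere. The Frobenius of the dual algebra $A_*$ induces $F=Sq^0:\mathrm{Ext}^{s,t}\to\mathrm{Ext}^{s,2t}$. A *family* is a sequence $x_j=F^jx_0$. It is *nontrivial* if every $x_j\neq0$. We settle two conjectures about families.

**Hưng's conjecture** (2004; [PS, Conjecture 2.1]). For each $s$ there is an $N$ such that every iterate of $F$ is injective on $F^N(\mathrm{Ext}^{s,*})$.

**Uniform Doomsday Conjecture** (Burklund–Xu [BX, Conjecture 1.22]). For every nontrivial family $x_j$ there are $r\ge2$, a family $y_j$ and a fixed class $\gamma$ with $d_r(x_j)=\gamma\, y_j\neq0$ for $j\gg0$.

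The second refines Minami's New Doomsday Conjecture [Mi], which says that only finitely many members of a family survive.

### Previous results

The operation $F$ is injective for $s\le3$ (Wang, Palmieri [Pa]). The groups $\mathrm{Ext}^s$ are completely known for $s\le5$ (Lin [Li], Chen [Ch]). Hưng proved the analogue of his conjecture for the domain of the Singer transfer; see [PS].

Minami's conjecture holds in filtration 1 (Adams) and filtration 2 (Hill–Hopkins–Ravenel). Bruner's power operation formulas [BMMS] give infinite families of differentials, but the nonvanishing of their targets must be checked separately. Burklund and Xu proved $d_4(h_j^3)=h_0^3g_{j-2}\ne0$ for $j\ge 6$ [BX]. I know of no previous stability theorem valid in all filtrations.

### New results

**Theorem A.** Fix $s$ and a 2-adic integer $v$. There is an $N$ such that the following hold for every integer $u\equiv v \pmod{2^N}$.

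1. If $v\notin\mathbb Z_{\ge0}$, then $\mathrm{Ext}^{s,u}=0$.
2. If $v\in\mathbb Z_{\ge0}$, multiplication $\bigoplus_i\mathrm{Ext}^{i,v}\otimes\mathrm{Ext}^{s-i,u-v}\to\mathrm{Ext}^{s,u}$ is an isomorphism.
3. If $v=0$, then $F:\mathrm{Ext}^{s,u}\to\mathrm{Ext}^{s,2u}$ is an isomorphism.

Consequently **Hưng's conjecture is true**, and in each filtration the indecomposables are spanned by finitely many families.

Following Palmieri [Pa], invert $F$:
$$P^{s,t}=\operatorname{colim}_n\mathrm{Ext}^{s,2^nt},\qquad t\in\mathbb Z[1/2].$$
By Theorem A these groups are finite. For $x\in P^{s,t}$ and $n\gg0$, there is a unique $x[n]\in\mathrm{Ext}^{s,2^nt}$ mapping to $F^nx$. The algebraic Steenrod operations [Ma] give operations
$$sq^k=F^{-1}Sq^k:P^{s,t}\to P^{s+k,t}.$$

**Theorem B.** For each $t$ there is a spectral sequence $\mathbf E_r^{s,v}$ with
$$\mathbf E_2^{s,v}=\bigoplus_i\mathrm{Ext}^{i,v}\otimes P^{s-i,t}.$$
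For fixed $r,s,v$ and all $n\gg0$, the map $\gamma\otimes y\mapsto\gamma\cdot y[n]$ induces an isomorphism $\mathbf E_r^{s,v}\cong E_r^{s,2^nt+v}$ commuting with $d_r$.

In particular, each nontrivial family $x_j$ satisfies exactly one of the following:

- For every $r$, the class $x_j$ survives to $E_r$ once $j$ is large enough.
- There are $r$ and finitely many fixed $\gamma_i\in\mathrm{Ext}^{*,r-1}$, $y_i\in P$ with $d_r(x_j)=\sum_i\gamma_i\,y_i[j]\ne0$ for all $j\gg0$.

**Theorem C.** If $x\in P$ and $sq^kx\neq0$ for some $k\ge1$, then $x[n]$ supports a nonzero differential of length at most $k+1$ for all $n\gg0$. Thus Minami's conjecture holds for all such families, in every filtration.

**Theorem D. The Uniform Doomsday Conjecture is false.** For $k$ sufficiently large, and $l$ sufficiently large relative to $k$, a counterexample in filtration 12 is the family generated by
$$\alpha=h_1^3h_5\cdot h_{k+1}^3h_{k+4}\cdot h_{l+1}^3h_{l+4}\;+\;h_0p_0\,(f_kc_{l+1}+c_{k+1}f_l).$$

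This family does die, by a $d_3$. What fails is the predicted form $\gamma\,y_j$, and Theorem B gives the correct form. We do not exclude the first alternative of Theorem B, and Minami's conjecture remains open in general. Our thresholds are not explicit.

### Method

Baues and Jibladze [BJ] lift a resolution over $A$ to an algebra over $\mathbb Z/4$ and read off $d_2$ from the data needed to complete the lift. We apply this idea after inverting Frobenius. The cobar resolution then lifts uniquely, to $\mathbb Z/4$ and even to the 2-complete sphere. Theorem A shows that this lift computes every differential on a family in the stable range.

The lifting uses Lurie's theory of spherical Witt vectors [Lu2, §5.2]. The use of Frobenius kernels and finite groups of points is inspired by generic cohomology [CPSK].

## 1. Frobenius kernels

Let $G=\operatorname{Spec}A_*$, where $A_*=\mathbb F_2[\xi_1,\xi_2,\dots]$, so that $\mathrm{Ext}=H^*(G)$. Let
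$$G_n=\operatorname{Spec}A_*/(\xi_1^{2^n},\xi_2^{2^n},\dots).$$
It corresponds to the normal sub-Hopf algebra $D_n\subset A$ spanned by the Milnor elements $Sq(r_1,r_2,\dots)$ with all $r_i<2^n$. The quotient $G/G_n$ is a copy of $G$ with degrees multiplied by $2^n$. Under this identification, inflation to $G$ is $F^n$.

**Lemma 1.** Fix $n$ and $j$. For $m\gg0$, the restriction $H^j(G_m)\to H^j(G_n)$ has finite-dimensional image.

*Proof.* Let $V\subset H^*(\mathbb{RP}^\infty)=\mathbb F_2[x]$ be the span of the $x^{2^a}$. Let $\Phi$ be the doubling functor on $A$-modules, so that $\Phi V\subset V$ with quotient $\Sigma\mathbb F_2$.

Let $\mathcal C$ be the class of $A$-modules having a finite filtration whose layers are subquotients of modules $\Sigma^aV^{\otimes d}$, with $a\in\mathbb Z$ and $d\ge0$. This class is closed under subquotients, extensions, tensor products and $\Phi$.

*(a) Every $M\in\mathcal C$ is finitely generated over some $D_m$.*

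For $d\geq1$, the submodule $\Phi(V^{\otimes d})\subset V^{\otimes d}$ consists of top squares, hence of decomposables. The quotient is filtered by modules $\Sigma^a\Phi(V^{\otimes(d-a)})$ with $a\ge1$. By induction, $V^{\otimes d}$ is finitely generated over $A$. So are its subquotients, since the category of unstable modules is locally noetherian [Sc, §1.8].

The element $Sq(r_1,r_2,\dots)$ kills unstable classes of degree less than $\sum r_i$. Thus $Ay=D_my$ for an unstable class $y$ of degree less than $2^m$. This proves (a).

*(b) If $M\in\mathcal C$, then the $A$-module $\mathrm{Tor}^{D_n}_j(\mathbb F_2,M)$ lies in $\mathcal C$.*

We use induction on $n$, the case $n=0$ being trivial. The filtration $V\supset\Phi V\supset\dots\supset\Phi^nV\supset0$ has layers on which $D_n$ acts trivially. Hence every $M\in\mathcal C$ has a finite filtration by $A$-submodules with this property. If $D_n$ acts trivially on $M$, then
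$$\mathrm{Tor}^{D_n}_j(\mathbb F_2,M)=\mathrm{Tor}^{D_n}_j(\mathbb F_2,\mathbb F_2)\otimes M.$$
So it suffices to treat $M=\mathbb F_2$.

The algebra $D_1$ is exterior on the Milnor primitives. Its cohomology is $\mathbb F_2[q_0,q_1,\dots]$, with the standard coaction $q_a\mapsto\sum_i\xi_{a-i}^{2^{i+1}}\otimes q_i$. Dually,
$$\mathrm{Tor}_j^{D_1}(\mathbb F_2,\mathbb F_2)=\Sigma^{-j}\Phi(\Gamma^jV),\qquad \Gamma^jV=(V^{\otimes j})^{\Sigma_j}\in\mathcal C.$$
The Hochschild–Serre spectral sequence is a spectral sequence of $A$-modules
$$\Sigma^{-j}\Phi\,\mathrm{Tor}_i^{D_{n-1}}(\mathbb F_2,\Gamma^jV)\Longrightarrow\mathrm{Tor}_{i+j}^{D_n}(\mathbb F_2,\mathbb F_2).$$
This proves (b).

By (a) and (b), the space $\mathbb F_2\otimes_{D_m}\mathrm{Tor}_j^{D_n}(\mathbb F_2,\mathbb F_2)$ is finite-dimensional for large $m$. Its dual is $H^j(G_n)^{G_m}$, which contains the image of restriction. ∎

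## 2. Proof of Theorem A

A tower of vector spaces $(T_n)$ is *pro-zero* if for each $n$ some map $T_m\to T_n$ is zero. A map of towers is a *pro-isomorphism* if its kernel and cokernel are pro-zero. Pro-zero towers form a Serre class, so the comparison theorem for first-quadrant spectral sequences applies to pro-isomorphisms.

Put
$$L_n^s(v)=\bigoplus_{u\equiv v\ (2^n)}\mathrm{Ext}^{s,u},$$
with inclusions as transition maps. Let $M_n^j$ be the part of $H^j(G_n)$ in degrees congruent to $v$ modulo $2^n$. The coordinate ring of $G/G_n$ lies in degrees divisible by $2^n$. So we have a tower of Hochschild–Serre spectral sequences
$$H^i(G/G_n;M_n^j)\Longrightarrow L_n^{i+j}(v).\tag{1}$$
Its transition maps are given by inflation in the group and restriction in the coefficients.

Fix $n$ and $j$. By Lemma 1, the images of $M_m^j\to M_n^j$ for large $m$ lie in one bounded range of nonnegative degrees. Once $m$ is large enough, the only degree in that range that can be congruent to $v$ modulo $2^m$ is $v$ itself.

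If $v\notin\mathbb Z_{\ge0}$, it follows that $(M_n^j)$ is pro-zero. By (1), so is $(L_n^s(v))$. Its transition maps are injective, so it vanishes for large $n$. This proves part 1.

Now let $v\in\mathbb Z_{\ge0}$ and $2^n>v$. The lowest degree part of $M_n^j$ is the trivial subcomodule $H^{j,v}(G_n)=\mathrm{Ext}^{j,v}$, and the quotient tower is pro-zero. Therefore
$$\mathrm{Ext}^{j,v}\otimes H^i(G/G_n)\to H^i(G/G_n;M_n^j)$$
is a pro-isomorphism. Its image consists of permanent cycles, since it is spanned by products of classes restricted from $G$ with classes on the bottom row. Comparing with the spectral sequence having zero differentials, we get a pro-isomorphism
$$\bigoplus_j\mathrm{Ext}^{j,v}\otimes\mathrm{Ext}^{s-j,*}\longrightarrow L_n^s(v),\qquad\gamma\otimes x\mapsto\gamma\,F^nx.\tag{2}$$
The transition maps on the left are $1\otimes F$.

For $v=0$, this says that $F^n:\mathrm{Ext}^{s,*}\to L_n^s(0)$ is a pro-isomorphism. By two-out-of-three, so are
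$$\bigoplus_j\mathrm{Ext}^{j,v}\otimes L_n^{s-j}(0)\to L_n^s(v)\qquad\text{and}\qquad F:L_n^s(0)\to L_{n+1}^s(0).$$
Both maps are direct sums over $u$ of maps that do not depend on $n$. Their kernels and cokernels therefore have injective transition maps, and so vanish for large $n$. This proves parts 2 and 3.

Hưng's conjecture follows from part 3, because $F^N(\mathrm{Ext}^{s,*})\subset L_N^s(0)$.

Finally, cover the compact space $\mathbb Z_2$ by finitely many sets $v+2^{N(v)+1}\mathbb Z_2$. If $u$ lies in such a set and $u\ne v$, then $\mathrm{Ext}^{s,u}$ is zero, or decomposable, or in the image of $F$. Only finitely many degrees remain, which proves the last assertion. ∎

**Corollary 2.** Fix $t,t'$ and a bound on the filtration. For $k\gg0$, multiplication $P^{*,t}\otimes P^{*,2^kt'}\to P^{*,t+2^kt'}$ is an isomorphism in that range, provided $t\geq 0$.

*Proof.* Choose $n$ so that part 3 applies, in the given range, to every integer combination of $2^nt$ and $2^nt'$. Then apply part 2 with $v=2^nt$. ∎

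## 3. Lifting the cobar resolution: proof of Theorem B

### 3.1. Conventions

Write $H=H\mathbb F_2$ and $H^k=H^{\otimes(k+1)}$. For a cosimplicial spectrum $Y$, put
$$Y[a,b]=\operatorname{Tot}\tau_{[a,b]}Y,$$
where truncation is applied levelwise. These spectra define a spectral sequence with
$$E_2^{s,t}=\pi_{t-s}Y[t,t]=H^s(\pi_tY).$$
A class survives to $E_r$ exactly when it lifts to $Y[t,t+r-2]$, and $d_r$ is induced by the next boundary map. This is the Bousfield–Kan spectral sequence from $E_2$ on [Le, §6]. For $Y=H^\bullet$ it is the Adams spectral sequence, and we write $H[a,b]$ for its layers.

The functor $Y\mapsto Y[a,b]$ commutes with products. It also commutes with filtered colimits, since the truncated spectra are uniformly bounded above.

### 3.2. The lift

In this section, *graded* means graded by $\mathbb Z[1/2]$ with Day convolution. We call this grading the *weight*.

**Lemma 3** (after [Lu2, §5.2]). Let $U$ and $B$ be connective $E_\infty$-rings, both graded or both ungraded. Suppose $H\otimes U$ is a discrete perfect $\mathbb F_2$-algebra $R$. Suppose that in each weight $B$ is 2-complete and $\pi_0B$ is 2-adically complete. Then
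$$\operatorname{Map}_{E_\infty}(U,B)\simeq\operatorname{Hom}(R,\pi_0B/2).$$

*Proof.* The $E_\infty$-cotangent complex of a perfect $\mathbb F_2$-algebra over $\mathbb F_2$ vanishes [Lu2, §5.2]. Forgetting the grading commutes with forming cotangent complexes. Hence $H\otimes L_U=0$. Since $L_U$ is connective, $L_U/2=0$. So the space of derivations from $U$ into any weightwise 2-complete module is contractible.

The ring $B$ is obtained from $\pi_0B/2$ through the tower $\pi_0B/2^i$ and then the Postnikov tower. Every step is a square-zero extension by such a module [Lu1, §7.4.1]. Maps from $U$ therefore lift uniquely at each step. ∎

The cosimplicial ring $\pi_*H^\bullet=A_*^{\otimes\bullet}$ is the cobar construction. Let $R^\bullet$ be its perfection, obtained by adjoining all 2-power roots, with internal degree as weight. Then $H^s(R_t^\bullet)=P^{s,t}$.

Each $R^k$ is the monoid algebra $\mathbb F_2[\mathcal M_k]$ on the monomials with exponents in $\mathbb Z[1/2]_{\ge0}$. Let $W^k$ be the weightwise 2-completion of $\mathbb S[\mathcal M_k]$. By Lemma 3,
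$$\operatorname{Map}(W^k,W^{k'})\simeq\operatorname{Hom}(R^k,R^{k'}).$$
So the cosimplicial structure lifts uniquely and coherently, giving a cosimplicial graded $E_\infty$-ring $W^\bullet$.

Define $\mathbf E_r$ to be the spectral sequence of $H^\bullet\otimes W_t^\bullet$. Each $W_t^k$ is a completed sum of copies of $\mathbb S$, so
$$\pi_*(H^\bullet\otimes W_t^\bullet)=\pi_*H^\bullet\otimes R_t^\bullet.$$
The Eilenberg–Zilber theorem gives the stated $\mathbf E_2$-term. Each of its groups is finite by Theorem A.

### 3.3. The comparison map

Fix $\ell\ge0$. We first assemble the spectra $\Sigma^{-T}\tau_{[T,T+\ell]}H^\bullet$ into a ring, for $T$ sufficiently divisible.

Give $\mathbb Z$-graded spectra the t-structure in which an object is connective when its weight $T$ part is $T$-connective for every $T$. This t-structure is compatible with the tensor product. Start with the graded ring equal to $H^\bullet$ in each weight, take its connective cover, and truncate at $\ell$. We obtain a cosimplicial graded $E_\infty$-ring with weight $T$ part $\tau_{[T,T+\ell]}H^\bullet$. It is an algebra over
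$$K=\tau_{\le\ell}\mathbb S_{(2)}\times_{H\mathbb Z_{(2)}}H\mathbb Z.$$

The Picard spectrum $\operatorname{pic}(K)$ has $\pi_1=\{\pm1\}$ and $\pi_i=\pi_{i-1}K$ for $i\ge2$. These are finite 2-groups, and almost all are zero. Consider the homomorphism $\mathbb Z\to\pi_0\operatorname{pic}(K)$ sending $1$ to $\Sigma^{-1}K$. The obstruction to lifting it to a map of spectra lies in $[H\mathbb Z,\Sigma\tau_{\ge1}\operatorname{pic}(K)]$. This group is killed by some $2^e$.

Hence there is a symmetric monoidal functor $2^e\mathbb Z\to\operatorname{Pic}(K)$ sending $T$ to $\Sigma^{-T}K$. Tensoring with it weightwise over $K$ gives a cosimplicial graded $E_\infty$-ring
$$B_T^\bullet\simeq\Sigma^{-T}\tau_{[T,T+\ell]}H^\bullet,\qquad T\in2^e\mathbb Z.$$
On homotopy groups its product is that of $\pi_*H^\bullet$, since the only ambiguities are signs.

Regrade by setting $B(n)_t=B_{2^nt}$ if $2^nt\in2^e\mathbb Z$, and $B(n)_t=0$ otherwise. Form the reduced product
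$$B(\infty)=\operatorname{colim}_m\prod_{n\ge m}B(n).$$
It is connective and $\ell$-truncated, and its homotopy groups are $\mathbb F_2$-vector spaces.

The formula $z\mapsto(z^{2^n})_{n\gg0}$ defines a map of cosimplicial graded rings $R^\bullet\to\pi_0B(\infty)^\bullet$. By Lemma 3 it lifts to $W^\bullet\to B(\infty)^\bullet$. Multiplying by the diagonal map $\tau_{\le\ell}H^\bullet\to B(\infty)_0^\bullet$ gives
$$\tau_{\le\ell}(H^\bullet\otimes W_t^\bullet)=(\tau_{\le\ell}H^\bullet)\otimes W_t^\bullet\longrightarrow B(\infty)_t^\bullet.\tag{3}$$

By §3.1, the spectral sequence of the target is the reduced product of those of the $B_{2^nt}^\bullet$. The groups in the source spectral sequence are finite. So in each bidegree and on each page, (3) is represented by a sequence of linear maps indexed by $n$, and these commute with the differential for $n\gg0$.

On $E_2$ these maps are $\gamma\otimes y\mapsto\gamma\,y[n]$. They are isomorphisms for $n\gg0$ by Theorem A. Each group on page $r+1$ is the homology of three groups on page $r$. By induction, the maps are isomorphisms for $n\gg0$ on every fixed page and in every fixed bidegree.

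It remains to remove the truncations. A given group and its outgoing differential depend, in the same inductive sense, on finitely many bidegrees of $E_2$. So the upper truncation has no effect when $\ell$ is large. With $T=2^nt$, the map $\tau_{\ge T}H^\bullet\to H^\bullet$ is an isomorphism on $E_2^{s,T+v}$ for $v\ge0$. For each fixed $v<0$ and $s$, it is also an isomorphism for $n\gg0$, by Theorem A(1). So the lower truncation has no effect either.

Finally, $\mathbf E_2^{s,v}=0$ for $v<0$. Hence a nonzero class $1\otimes x\in\mathbf E_2^{s,0}$ is never a boundary. It either survives every page or supports a first nonzero differential. This gives the two alternatives of Theorem B. ∎

## 4. Identifying differentials

Fix $t$. For a spectrum $Z$ with finitely many nonzero homotopy groups, all finite 2-groups, put
$$\mathcal W(Z)=\operatorname{Tot}(Z\otimes W_t^\bullet).$$
This functor is exact, and $\pi_{-s}\mathcal W(H)=P^{s,t}$. On spectra with 2-power torsion homotopy, tensoring with $W_t^k$ amounts to taking a direct sum of copies. Totalizing one variable at a time therefore gives equivalences
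$$(H^\bullet\otimes W_t^\bullet)[a,b]\simeq\mathcal W(H[a,b]),\tag{4}$$
compatible with the boundary maps.

**Lemma 4.** The map $\mathcal W(Sq^k):\mathcal W(H)\to\Sigma^k\mathcal W(H)$ induces $sq^k$ on $P$.

*Proof.* Every class of $P$ comes from the analogous ring $P(U)$ for a quotient group $U=\operatorname{Spec}\mathbb F_2[\xi_1,\dots,\xi_m]$ of $G$. Both operations are defined on $P(U)$, compatibly with inflation. So we may work with $U$.

For $q$ a power of 2, evaluation at $\mathbb F_q$-points gives
$$\rho_q:P(U)\to H^*(U(\mathbb F_q);\mathbb F_2)\otimes\mathbb F_q.$$
Let $\mathbb S_q$ be the finite étale extension of $\mathbb S_2^\wedge$ with residue field $\mathbb F_q$. By Lemma 3, evaluation lifts to a cosimplicial map into the $\mathbb S_q$-valued functions on the nerve of $U(\mathbb F_q)$. Hence $\rho_q$ carries $\mathcal W(Sq^k)$ to $Sq^k\otimes1$.

By naturality of the algebraic operations, $\rho_q$ carries the algebraic $Sq^k$ to $Sq^k\otimes\mathrm{Frob}$, and $F$ to $1\otimes\mathrm{Frob}$. So it also carries $sq^k$ to $Sq^k\otimes1$.

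It remains to show that each nonzero $z\in P^{s,t}(U)$ with $t>0$ is detected by some $\rho_q$. Choose $j$ so large that $2^j-i$ is positive and has more than $sm$ ones in its binary expansion whenever $1\le i\le s2^{m+1}$. After applying a power of $F$, we may assume that $z$ comes from a nonzero class in $H^{s,T}(U)$ with $2^j\mid T$. Take $q>T+1$.

The ring of functions on $U(\mathbb F_q)$ is $\mathbb F_q[\xi_1,\dots,\xi_m]/(\xi_i^q-\xi_i)$. It is graded modulo $q-1$ and filtered by degree. Its associated graded Hopf algebra is $Q=\mathbb F_q[\xi_1,\dots,\xi_m]/(\xi_i^q)$.

Consider the summand of the group cochain complex in degree $T$ modulo $q-1$. Its lowest filtration stage is the degree $T$ cobar complex of $U$, with scalars extended to $\mathbb F_q$. The remaining layers are the cobar complexes of $Q$ in degrees $T+i(q-1)$, for $i\ge1$. It suffices to show that these layers have no $H^{s-1}$.

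By the May spectral sequence, the degree of a nonzero class in that group is a sum of $s-1$ numbers $2^a(2^b-1)$ with $2^a<q$ and $b\le m$. Such a sum is less than $s2^mq$ and has at most $sm$ binary ones. The first bound forces $i\le s2^{m+1}$. But $T+i(q-1)\equiv2^j-i\pmod{2^j}$, which contradicts the second bound. ∎

**Proof of Theorem C.** The projection $\iota:H[0,k]\to H$ equalizes the two cofaces $H\rightrightarrows\tau_{\le k}(H\otimes H)$. The composite
$$H\otimes H\xrightarrow{1\otimes Sq^k}\Sigma^kH\otimes H\xrightarrow{\ \mu\ }\Sigma^kH$$
factors through $\tau_{\le k}(H\otimes H)$. Its composites with the two cofaces are $Sq^k$ and $0$. Hence $Sq^k\circ\iota=0$.

If $1\otimes x$ survives to $\mathbf E_{k+2}$, then by (4) it lifts to $\mathcal W(H[0,k])$. Lemma 4 then gives $sq^kx=0$. So if $sq^kx\ne0$, the class supports a nonzero $d_r$ with $r\le k+1$, and Theorem B applies. ∎

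Let $C$ be the cochain complex of $\pi_0W^\bullet$, with the cup product. It is a torsion-free differential graded ring with $H^*(C/2)=P$. By Lemma 4 its first Bockstein is $sq^1$. Let $\beta_2$ be its second Bockstein, a derivation of $\ker sq^1/\operatorname{im}sq^1$.

**Proposition 5.** For $x\in P$, we have in $\mathbf E$
$$d_2(1\otimes x)=h_0\otimes sq^1x,\qquad d_2(h_0\otimes x)=h_0^2\otimes sq^1x.$$
If $sq^1x=0$, then
$$d_3(1\otimes x)=h_0^2\otimes\beta_2x+h_1\otimes sq^2x.$$
The $d_2$-boundaries in this last bidegree are exactly $h_0^2\otimes\operatorname{im}sq^1$.

*Proof.* In internal degrees at most 2, $\mathrm{Ext}$ has basis $1,h_0,h_0^2,h_1$, detecting $1,2,4,\eta$. So $H[0,1]=H\mathbb Z/4$ and $H[2,2]=H\oplus\Sigma H$. Also, $H[0,2]$ has $\pi_0=\mathbb Z/8$ and $\pi_1=\mathbb Z/2$, generated by $\eta\cdot1$.

Consider the boundary map $H\mathbb Z/4\to\Sigma H\oplus\Sigma^2H$. Its first component classifies the extension $\mathbb Z/8$. Its second component is nonzero, since otherwise $\Sigma H$ would split off $H[0,2]$ and $\eta\cdot 1$ would vanish. The only nonzero class in $H^2(H\mathbb Z/4;\mathbb F_2)$ is $Sq^2$ of the reduction map. Now apply (4) and Lemma 4. ∎

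The first formula agrees with Bruner's $d_2(Sq^0x)=h_0Sq^1x$ on families.

## 5. The counterexample

### 5.1. Published input

We use the following facts.

**(I)** [Li] Through filtration 4, $\mathrm{Ext}$ is generated by the $h_i$, the $c_i\in\mathrm{Ext}^{3,11\cdot2^i}$, and the filtration 4 indecomposables
$$d_i,\ e_i,\ f_i,\ g_{i+1},\ p_i,\ D_3(i),\ p_i'.$$
Their internal degrees are $2^i$ times $18,21,22,24,37,65,73$, respectively. The only relations are
$$h_ih_{i+1}=h_ih_{i+2}^2=h_i^2h_{i+3}^2=0,\qquad h_{i+1}^3=h_i^2h_{i+2},$$
and $h_jc_i=0$ for $j=i-1,i,i+2,i+3$.

**(II)** [Li] In $\mathrm{Ext}^5$, the products $h_jp_j=h_{j+1}d_{j+1}$ and $h_je_j=h_{j+2}d_j$ are nonzero for all $j\ge0$. In the lambda algebra, $p_0$ is represented by
$$\lambda_{14}\lambda_5\lambda_7^2+\lambda_{10}\lambda_9\lambda_7^2+\lambda_6\lambda_9\lambda_{11}\lambda_7.$$

**(III)** [BNT, Proposition 4] $Sq^1c_0=f_0$ and $Sq^2c_0=h_0e_0$. The first equation fixes our choice of the indecomposable $f_0$.

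**(IV)** [BX] The class $h_j^3$ survives to $E_4$ for large $j$.

Work in $P$, and put
$$a=h_1^3h_5\in P^{4,38},\qquad a'=h_0p_0\in P^{5,38},\qquad b=h_1^3h_4\in P^{4,22}.$$
By (I),
$$P^{3,6}=\langle h_1^3\rangle,\quad P^{3,36}=\langle h_1^2h_5\rangle,\quad P^{3,22}=\langle c_1\rangle,\quad P^{4,38}=\langle a\rangle,\tag{5}$$
and $b,f_0$ are linearly independent.

The total operation $\sum_i sq^i$ sends $h_j$ to $h_j+h_{j-1}^2$. By the Cartan formula and (I), every $sq^i$ with $i>0$ kills $h_1^3$, $a$ and $b$. By (II) and (III),
$$sq^1c_1=f_0,\qquad sq^2c_1=h_0e_0\neq0.\tag{6}$$
In particular, $b$ is nonzero in $sq^1$-homology.

### 5.2. A second Bockstein

**Lemma 6.** In $P$, we have $\langle h_0^2,h_1^2,h_4^2\rangle=\{a'\}$.

*Proof.* The indeterminacy $h_0^2P^{3,36}+P^{3,6}h_4^2$ vanishes by (5) and (I). We compute one element of the bracket in the lambda algebra, whose relations are
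$$\lambda_i\lambda_{2i+1+m}=\sum_{\nu\ge0}\binom{m-\nu-1}{\nu}\lambda_{i+m-\nu}\lambda_{2i+1+\nu}.$$
Here $\lambda_3$ and $\lambda_7$ are cycles, $d\lambda_5=\lambda_3\lambda_1$, and $d\lambda_9=\lambda_7\lambda_1+\lambda_5\lambda_3$. The relations give $\lambda_i\lambda_{2i+1}=0$ and
$$\lambda_0\lambda_7=\lambda_6\lambda_1+\lambda_4\lambda_3,\quad \lambda_0\lambda_6=\lambda_5\lambda_1+\lambda_4\lambda_2+\lambda_3^2,\quad\lambda_1\lambda_7=\lambda_5\lambda_3,\quad\lambda_1\lambda_5=\lambda_3^2.$$
Hence
$$\lambda_0^2\lambda_7^2=\lambda_5\lambda_3^3+\lambda_3^2\lambda_5\lambda_3=d(\lambda_9\lambda_3^2+\lambda_3\lambda_5\lambda_7).$$
Apply the endomorphism $\lambda_i\mapsto\lambda_{2i+1}$. We obtain $\lambda_1^2\lambda_{15}^2=dw$, where $w=\lambda_{19}\lambda_7^2+\lambda_7\lambda_{11}\lambda_{15}$.

Next use
$$\lambda_0\lambda_{19}=\lambda_{18}\lambda_1+\lambda_{16}\lambda_3+\lambda_{14}\lambda_5+\lambda_{10}\lambda_9,$$
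$$\lambda_1\lambda_{11}=\lambda_9\lambda_3,\qquad\lambda_3\lambda_{11}=\lambda_7^2,\qquad\lambda_3\lambda_{15}=\lambda_{11}\lambda_7.$$
These give
$$\lambda_0w=\lambda_{14}\lambda_5\lambda_7^2+\lambda_{10}\lambda_9\lambda_7^2+\lambda_6\lambda_9\lambda_{11}\lambda_7,$$
which represents $p_0$ by (II). Since $\lambda_0^2\lambda_1^2=0$, the bracket contains $[\lambda_0^2w]=h_0p_0$. ∎

**Lemma 7.** We have $\beta_2a=a'$, and this class is nonzero in $sq^1$-homology.

*Proof.* Choose 1-cochains $X_j\in C$ lifting cocycles for $h_j$. Then $dX_j=2\Theta_{j-1}$, where $\Theta_{j-1}$ is an integral cocycle whose reduction represents $h_{j-1}^2$.

Since $h_2h_4^2=0$, we can write $X_2\Theta_4=dY+2J$. Applying $d$ and dividing by 2 gives
$$\Theta_1\Theta_4=dJ.$$
Since $h_0^2h_1^2=0$, we can also write
$$\Theta_0\Theta_1=dD+2\Omega.$$

Then $d(X_1\Theta_1-2D)=4\Omega$, so the reduction of $\Omega$ represents $\beta_2(h_1^3)$. This class lies in $sq^1P^{3,6}$ by (IV), Theorem B and Proposition 5. By (5) that subspace is zero. So $\Omega$ is a coboundary modulo 2.

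The cochain
$$Z=(X_1\Theta_1-2D)X_5-2X_1J$$
reduces to a representative of $a$. The Leibniz rule gives
$$dZ=4\,(\Omega X_5+D\Theta_4-\Theta_0J).$$
Modulo 2, the first term in parentheses is a coboundary. The other two together represent an element of $\langle h_0^2,h_1^2,h_4^2\rangle$. By Lemma 6, $\beta_2a=a'$.

Finally, $a'\neq0$ by (II), and $sq^1P^{4,38}=0$ by (5). ∎

By Proposition 5, we have proved along the way that
$$d_3(h_{j+1}^3h_{j+5})=h_0^2h_jp_j\ne0\qquad(j\gg0).$$

### 5.3. Proof of Theorem D

Apply Corollary 2 twice. For $k$ large, and then $l$ large, the map
$$P^{*,38}\otimes P^{*,22}\otimes P^{*,22}\to P^{*,t_0},\qquad x\otimes y\otimes z\mapsto x\cdot F^ky\cdot F^lz,$$
is an isomorphism through filtration 15. Here $t_0=38+22\cdot2^k+22\cdot2^l$. The map respects the operations $sq^i$ by the Cartan formula.

By Lemma 7, $sq^1a'=0$. So (6) identifies the class of Theorem D as
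$$\alpha=a\otimes b\otimes b+sq^1(a'\otimes c_1\otimes c_1).$$
We record three properties.

1. We have $sq^1\alpha=0$.

2. We have $\beta_2\alpha=\beta_2(a\otimes b\otimes b)$. In the Künneth decomposition of $sq^1$-homology, its component in filtrations $(5,4,4)$ is $a'\otimes b\otimes b$. This is nonzero by Lemma 7 and §5.1. So $\beta_2\alpha\notin\operatorname{im}sq^1$.

3. We have $sq^2(a\otimes b\otimes b)=0$, so
$$sq^2\alpha=sq^2(a'\otimes f_0\otimes c_1+a'\otimes c_1\otimes f_0).$$
Since $sq^1f_0=0$, its component in filtrations $(5,4,5)$ is $a'\otimes f_0\otimes h_0e_0$. This is nonzero by (6). So $sq^2\alpha\neq0$.

In particular $\alpha\neq0$ in $P$, so the family $\alpha_j=F^j\alpha$ is nontrivial. Choose a representative $u\in P^{13,t_0}$ of $\beta_2\alpha$, and put $u'=sq^2\alpha$. By Proposition 5 and Theorem B, for $j\gg0$,
$$d_2(\alpha_j)=0,\qquad d_3(\alpha_j)=h_0^2\,u[j]+h_1\,u'[j]\ne0.$$

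Suppose that $d_r(\alpha_j)=\gamma\,y_j\neq0$ for all large $j$, for a fixed class $\gamma$ and a family $y_j$. Then $r=3$. Comparing internal degrees gives
$$2^jt_0+2=|\gamma|+2^j|y_0|\qquad(j\gg0).$$
So $|\gamma|=2$, and $\gamma$ is $h_0^2$ or $h_1$. Let $y\in P$ be the image of $y_0$. By Theorem B and Proposition 5,
$$h_0^2\otimes u+h_1\otimes u'+\gamma\otimes y\ \in\ h_0^2\otimes\operatorname{im}sq^1.$$
If $\gamma=h_1$, this contradicts property 2. If $\gamma=h_0^2$, it contradicts property 3. ∎
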